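\documentclass[12pt]{amsart}
\usepackage{hyperref}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Primitive quantum groups containing an element of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-hyperoctahedral easy quantum groups $S_n\subset G\subset O_n^+$ were classified by Banica, Curran and Speicher, with a correction by Weber. We prove a classification which assumes neither easiness nor the inclusion $S_n\subset G$. If a primitive quantum group $G\subset O_n^+$ contains one orthogonal matrix $g\neq1$ with $n\geq C\,{\rm rank}(g-1)^5$, then its projective version is monoidally equivalent to one of eight explicit quantum groups, all of which occur. In large dimension, a single reflection therefore suffices.
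\end{abstract}

\maketitle

\section*{Introduction}

A linear group is severely restricted by the presence of an element which moves few directions. This principle goes back to Mitchell's work on reflections \cite{mit}, and was extended to elements with $g-1$ of small rank by Hall, Liebeck and Seitz \cite{hls} and by Guralnick and Saxl \cite{gsa}. In large dimension the primitive examples are essentially the classical, alternating and symmetric groups, acting on their natural modules.

Our purpose is to prove such a theorem for the subgroups of Wang's free orthogonal quantum group $O_n^+$ \cite{wan}. The closest earlier work can be summarized as follows:

\begin{enumerate}
\item Banica and Speicher \cite{bsp} call $S_n\subset G\subset O_n^+$ easy when its intertwiners are spanned by partitions. Banica, Curran and Speicher \cite[Theorem 6.5]{bcs} classified the non-hyperoctahedral ones. Weber \cite{web} added two missing examples to their list of 11, and Raum and Weber \cite{rwe} settled the hyperoctahedral case.

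\item Non-easy examples exist \cite{gwe}, \cite{maa}. The capping method of \cite{bcs} treats one partition at a time, and does not control cancellations in linear combinations.

\item Without easiness, $O_n\subset O_n^*$ is maximal \cite{bb+}, and so is $S_n\subset S_n^+$ for $n=4,5$ \cite{bbi}, \cite{ba2}. McCarthy \cite{mcc} treats the second inclusion for all $n$, up to moments of order six. In all these results $G$ is assumed to contain $S_n$.
\end{enumerate}

We remove both easiness and the assumption $S_n\subset G$. In place of ``non-hyperoctahedral'' we ask $G$ to be primitive, meaning that it preserves no nontrivial $*$-subalgebra of $M_n(\mathbb C)$. In place of $S_n$ we ask for one matrix $g\in G\cap O_n$ such that $r={\rm rank}(g-1)$ is nonzero and $n\geq Cr^5$, where $C$ is an absolute constant. Our main result, Theorem 8.1, says that the projective version $PG$ is then monoidally equivalent to one of the following:
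\begin{enumerate}
\item Free quantum groups: $PO_n^+,S_{n+1}^+$.
\item Lie groups: $PU_n,PO_n,PSO_n,PSp_n$.
\item Finite groups: $S_{n+1},A_{n+1}$.
\end{enumerate}

Here $Sp_n\subset U_n$, for $n$ even, and $PU_n=PO_n^*$ accounts for half-liberation. Compared with \cite{bcs}, the price of the weaker hypotheses is that $n$ must be large, and that we determine the tensor category of $PG$ rather than $G$ itself. The exponent 5 cannot be lowered below 2. We do not reach that value.

The substitute for capping is an elementary remark: in an invariant tensor, $g$ cannot act nontrivially on just one leg. This forces the first invariant which is not noncrossing to resemble a crossing. We make the resemblance exact by using the integrality of dimensions, together with the skein-theoretic classifications of Liu \cite{liu} and of Jones, Liu and Ren \cite{jlr}. The classification of finite simple groups enters once, through the list of 6-transitive groups.

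The plan is as follows. Sections 1--2 contain the basic estimates and the study of the tensor square. In 3--4 we locate the first crossing invariant, and in 5--6 we identify the category that it generates. In 7--8 we show that there are essentially no further invariants, and we deduce the classification. Section 9 lists what remains open.

\section*{0. Notation}

Let $G\subset O_n^+$ be a closed quantum subgroup, with fundamental representation $V=\mathbb C^n$. Representations are unitary and finite dimensional, and we often omit the sign $\otimes$. A constituent is an irreducible subrepresentation. We write $d_\alpha$ for the dimension of $\alpha$, and $P_\alpha$ for the projection onto it. We identify $V^2$ with the algebra $M_n$, on which $G$ acts by conjugation. The coefficients of this representation generate $C(PG)$.

An invariant tensor is a vector $x\in Fix(\alpha_1\otimes\ldots\otimes\alpha_k)$, and the factors are its legs. Since the antipode is involutive, cyclic permutations of the legs preserve invariance. Thus we place the legs on a circle, and regard intertwiners as invariant tensors. For an interval $I$ of legs, the partial trace $\rho_I$ of $|x\rangle\langle x|$ over the other legs is an intertwiner, called the density of $x$ on $I$. The weight of a subrepresentation $\gamma$ is $\Tr(P_\gamma\rho_I)/\|x\|^2$.

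The symbol $\|.\|$ denotes the Hilbert or Hilbert--Schmidt norm, and $\|.\|_\infty$ the operator norm. Finally, $E$ is the orthogonal projection from $End(\alpha)$ onto $End_G(\alpha)$.

\section{Primitive quantum groups}

We begin with the notion which replaces the non-hyperoctahedral condition.

\begin{definition}
A quantum group $G\subset O_n^+$ is called primitive if $\mathbb C$ and $M_n$ are the only $G$-invariant unital $*$-subalgebras of $M_n$.
\end{definition}

Considering $End_G(V)$, we see that $V$ is then irreducible. The hyperoctahedral quantum groups are not primitive, because they preserve the diagonal matrices.

An element $g\in G\cap O_n$ is a character of $C(G)$, so it acts on each representation $\alpha$ by a unitary $g_\alpha$. Let $p_\alpha$ be the range projection of $g_\alpha-1$, and set:
$$r_\alpha=\Tr(p_\alpha),\qquad\eps_\alpha=r_\alpha/d_\alpha$$
For $\alpha=V$ we simply write $p,r,\eps$. A numerical index refers to the corresponding leg of a tensor. Let $m$ be the least dimension of a nontrivial constituent of $M_n$.

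\smallskip
\emph{In sections 1--7 we consider a sequence of pairs $(G,g)$, with $G$ primitive, $r\geq1$ and $r^5/n\to0$.} We pass freely to subsequences, and all assertions are meant for $n$ large. We write $x\approx y$ when $\|x-y\|=o(\|x\|)$.

\begin{lemma}
Let $x$ be an invariant tensor, and let $\alpha,\beta$ be irreducible.
\begin{enumerate}
\item If the leg $i$ is irreducible, then $\eps_i\|x\|^2=\|p_ix\|^2\leq\sum_{j\neq i}\|p_ip_jx\|^2$.
\item For $0\neq\gamma\subset\alpha\beta$, the number $c=\Tr(P_\gamma(p_\alpha\otimes p_\beta))/d_\gamma$ satisfies $c\leq\eps_\alpha+\eps_\beta-\eps_\gamma\leq2c$.
\item We have $E(p_\alpha\otimes p)=\eps_\alpha\eps+A_\alpha$ with $\|A_\alpha\|^2\leq r_\alpha r/m$, and likewise for $p\otimes p_\alpha$.
\item If $x$ has four legs, and $\rho'$ is the restriction of $\rho_{23}$ to the constituents on which $g$ acts nontrivially, then $\|\rho'\|_\infty\leq(r_2+r_3)(r_4+r_1)\|\rho_{12}\|_\infty$.
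\end{enumerate}
\end{lemma}

\begin{proof}
(1) The density on the leg $i$ is scalar. Since $g$ fixes $x$, we have $p_i\prod_{j\neq i}(1-p_j)x=0$.

(2) The operator $p_\alpha\otimes1+1\otimes p_\beta-p_{\alpha\beta}$ lies between $p_\alpha\otimes p_\beta$ and its double, and both partial traces of $P_\gamma$ are scalar.

(3) We have $A_\alpha=E(p_\alpha\otimes(p-\eps))$. Any $y\in End_G(\alpha V)$ rotates to an intertwiner $\hat y$ defined on $M_n$. On the traceless matrices its singular values have multiplicity at least $m$, so they are at most $\|y\|/\sqrt m$. Hence $|\Tr(y(p_\alpha\otimes(p-\eps)))|\leq\|y\|\sqrt{r_\alpha r/m}$.

(4) Regard $x$ as an operator from the legs $2,3$ to the legs $4,1$. The top eigenspace of $\rho'$ contains an eigenvector of $g$ with eigenvalue different from 1. This vector is killed by $(1-p_2)(1-p_3)$, so its Schmidt rank is at most $r_2+r_3$. Similarly, its image has Schmidt rank at most $r_4+r_1$. Expand both vectors in Schmidt form. The value of $x$ on four unit vectors is at most $\|\rho_{12}\|_\infty^{1/2}$, so Cauchy--Schwarz gives the result.
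\end{proof}

\begin{lemma}
The element $g$ acts nontrivially on each nontrivial constituent of $M_n$. Moreover $m\geq n/2r$, and if $\beta$ is irreducible with $g_\beta=1$, then $V\beta$ and $\beta V$ are irreducible.
\end{lemma}

\begin{proof}
The constituents on which $g$ is trivial span an invariant $*$-subalgebra commuting with $g$, which must be $\mathbb C$. A nontrivial constituent $\mu$ therefore has $1\leq r_\mu\leq2\eps d_\mu$. The last assertion follows from $End_G(V\beta)\simeq Hom_G(V^2,\beta\bar\beta)$ and its mirror image.
\end{proof}

\section{The tensor square}

Write $M_n=S\oplus L$, where $L$ is the sum of the constituents of dimension at least $n^2/3$. In this section we show that $S$ is as for the orthogonal group, or as for the symmetric group.

\begin{proposition}
Either $S=\mathbb C$, or $m=O(n)$ and $d_S=O(r^3n)$.
\end{proposition}

\begin{proof}
Let $q\in End_G(V^2)$ be a projection of rank $d>0$, orthogonal to the scalars. Lemma 1.2 (1) gives:
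$$\eps d\leq\Tr(q(p\otimes p))+\|p_1qp_1\|^2+\|p_2qp_1\|^2$$
The first term is at most $\eps^2d+r\sqrt{d/m}$. The last one equals $\Tr(qp_1q\cdot qp_2q)$, so it is at most $\|p_1qp_1\|\,\|p_2qp_2\|$.

Now $\|p_iqp_i\|^2=\Tr(\rho E(p\otimes p))$, where $\rho$ is the density of $q$ on its two left, or two right, legs. On the scalars we have $\rho=d^2/n^2$ and $E(p\otimes p)=\eps$. On their complement, $\rho$ has trace at most $d$ and operator norm at most $4r^2$, by Lemmas 1.2 (4) and 1.3. There we also have $\|A_V\|_\infty\leq\|A_V\|/\sqrt m\leq r/m$. Dividing by $\eps d$, we obtain:
$$1\leq3\eps+\frac{n}{\sqrt{md}}+\frac{2d}{n^2}+2\min\left(\frac nm,\frac{2rn}{\sqrt{md}}\right)$$

If $d<n^2/3$ this gives $m=O(n)$, because $d\geq m$, and $d=O(r^2n^2/m)=O(r^3n)$. The sum of two subrepresentations of this size still has dimension below $n^2/3$. So we can add the constituents of $S$ one at a time, keeping the same bound.
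\end{proof}

Assume $S\neq\mathbb C$, and fix a nontrivial constituent $\mu\subset S$ of dimension $m$. By Lemma 1.2 (2) we have $r_\mu=O(r)$ and $r_S=O(r^4)$. Let $U$ be spanned by the rows of $p$ and of the matrices $pz$, with $z\in p_SS$. Then $\dim U=O(r^5)=o(n)$.

An intertwiner $\mu\otimes S\to M_n$ has four legs: $\bar\mu$, the row index, the column index, and $\bar S$, in this order. Let $Q$ be the projection, acting on the first two, onto the sum of the constituents of $\bar\mu V$ on which $g$ is trivial.

\begin{lemma}
Let $x:\mu\otimes S\to L$ be a nonzero intertwiner. If the rows of $p\,x(y\otimes z)$ lie in $U$ whenever $y$ is fixed by $g$, then $Qx\approx x$.
\end{lemma}

\begin{proof}
Take $\|x\|=1$. By definition of $L$ we have $\|\rho_{23}\|_\infty\leq3/n^2$, so the hypothesis gives:
$$\|(1-p_1)p_2x\|^2\leq3r\dim U/n^2=o(\eps)$$
Thus $\|p_1p_2x\|^2\sim\eps$. By Lemma 1.2 (4), $\rho'=(1-Q)\rho_{12}$ has operator norm $O(r^5/n^2)$. Its contribution to $\|p_1p_2x\|^2$ is therefore at most
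$$\eps_\mu\eps+\|\rho'\|_\infty^{1/2}\sqrt{r\eps_\mu}=O\big(\eps^2+\eps\sqrt{r^5/n}\big)=o(\eps)$$
The contribution of $Q\rho_{12}$ is at most $\eps\|Qx\|^2$, and the result follows.
\end{proof}

\begin{proposition}
If $S\neq\mathbb C$ then $S=\mathbb C\oplus\mu$, where $\mu\simeq V\beta$ with $d_\beta=1$ and $g_\beta=1$. The product $P_\mu(yz)$ on $\mu$ is nonzero.
\end{proposition}

\begin{proof}
The spaces $\mu,\mu^*$ generate $M_n$. After exchanging them if necessary, we may assume that the multiplication $\pi:\mu\otimes S\to M_n$ does not take its values in $S$. We claim that Lemma 2.2 applies to $x=P_L\pi$. Indeed, let $y$ commute with $g$. If $z$ does too, then $P_L(yz)$ commutes with $p$. If $z\in p_SS$, then $pyz=ypz$ and $P_S(yz)\in p_SS$.

Thus $Q\neq0$, and $\mu\simeq V\beta$ with $g_\beta=1$, by Lemma 1.3. The range of $Q$ is the obvious copy of $\bar\beta$ in $\bar\beta VV$. A unit invariant tensor in this range has density $1/n^2$ on the legs $2,3$, so $S$ has weight $d_S/n^2$ in it. Also $Q\pi=0$, because the first two legs of $\pi$ lie in a copy of $V$. Hence:
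$$\|x\|\sim\|QP_S\pi\|\leq\|\pi\|\sqrt{d_S}/n=o(\|\pi\|)$$

For $\gamma\subset M_n$ let $T_\gamma=\sum\bar y\otimes y$, the sum being over an orthonormal basis of $\gamma$. This is the rotation of $P_\gamma$, so it is an intertwiner with $\|T_\gamma\|^2=d_\gamma$. We have $T_S=T_S^*$. For $\mu$ we have $\sum yy^*=\sum y^*y=m/n$, so $\|T_\mu\|_\infty\leq m/n$. Moreover:
$$\Tr(T_\mu T_S^2)=\|P_S\pi\|^2\sim\|\pi\|^2=\frac mn\|T_S\|^2$$
It follows that $T_\mu T_S\approx(m/n)T_S$. The scalars contribute only $(d_S/n)^2=o(d_S)$ to $\|T_S\|^2$. So $T_\mu$ has a singular value $\sim m/n$ on the traceless matrices, of multiplicity at least $m$. From $\|T_\mu\|^2=m$ we get $m\leq(1+o(1))n$, hence $d_\beta=1$ and $m=n$.

This singular value now comes from a single constituent $\mu'$, of dimension $\sim n$, and the other ones on the traceless matrices are $o(1)$. Thus $T_S\approx P_{\mu'}T_SP_{\mu'}$, which is a multiple of $P_{\mu'}$, and then $T_\mu\approx P_{\mu'}$. We obtain $n=\langle T_\mu,T_S\rangle\sim\sqrt{nd_S}$, so $S=\mathbb C\oplus\mu$. Finally $\|P_S\pi\|^2\sim n$, while the terms involving the unit matrix contribute $O(1)$.
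\end{proof}

A basis of $\mu$ formed of self-adjoint matrices realizes $PG$ inside $O_n^+$. Since $End(\mu)\simeq M_n$ equivariantly and $r_\mu=r$, \emph{we replace $(G,V)$ by $(PG,\mu)$ when $S\neq\mathbb C$}. A positive multiple of $P_\mu(yz)$ then gives a product $y\circ z=\iota^*(y\otimes z)$ on $V$, with $\iota:V\to V^2$ isometric and $S=\mathbb C\oplus\iota V$. We have $(y\circ z)^*=z^*\circ y^*$. If $(\,,)$ is the bilinear scalar product, the form $(y\circ z,w)$ is cyclically invariant.

\begin{theorem}
If $S\neq\mathbb C$, the formula $yz=(y,z)1+\sqrt{n-1}\;y\circ z$ makes $B=\mathbb C\oplus V$ into a $C^*$-algebra, on which $G$ acts ergodically.
\end{theorem}

\begin{proof}
Let $I=\iota\iota^*$. Its rotation is $I':y\otimes z\mapsto\iota(y)\iota(z)$, and the rotation of the identity is $\Omega=nP_{\mathbb C}$. Choose $c$ such that $x=P_L(I'-c)$ has trace zero, and view $x$ as a map on $\iota V\otimes S$, vanishing on $\iota V\otimes\mathbb C$. The condition on rows in Lemma 2.2 holds as before, because $p(y\otimes z)=0$ when $y\in V$ is fixed by $g$. But $Qx=0$, so $x=0$.

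Thus $I'=c+aI+b\Omega$, a relation of the type studied in \cite{mps}. Rotating it gives $a=\pm1$ and $b=-ac$. Since $I'=1$ on the scalars, we get $c=1/(1-an)$. If $a=-1$ then $\Tr(I'^3)<0$, which is impossible because $\Tr(T_\gamma^3)=\sum|\Tr(yzw)|^2$. Hence:
$$\Omega+(n-1)I=1+(n-1)I'$$
Together with cyclicity, this is the associativity of $B$. The coefficient of 1 is a faithful positive trace, so $B$ is a $C^*$-algebra.
\end{proof}

We call this the \emph{permutation case}. When $S=\mathbb C$ we speak of the \emph{orthogonal case}, and we set $B=M_n$.

\section{The free case}

The spaces $\mathcal P_k=Fix(B^{\otimes k})$ form a subfactor planar algebra of modulus $\delta=\sqrt{\dim B}$, whose even part is $Rep(PG)$; see \cite{ba1}. If $\mathcal P$ is the Temperley--Lieb algebra $TL$, then $PG$ is monoidally equivalent to $PO_n^+$ or to $S_{n+1}^+$. \emph{From now on we assume $\mathcal P\neq TL$}, and we let $\ell$ be minimal with $\mathcal P_\ell\neq TL_\ell$.

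We use Jones' annular technique \cite{jo1}, \cite{jo2}. Let $e_i$ be the Jones projections, $f_j$ the Jones--Wenzl projections, and $d_j=U_j(\delta)$ their traces, where $U_j$ are the Chebyshev polynomials. As in \cite{kna}, the inequalities $e_ie_{i+1}+e_{i+1}e_i\geq-(e_i+e_{i+1})/\delta$ give:
\begin{equation}\label{gap}
\Big(\sum e_i\Big)^2\geq\Big(1-\frac2\delta\Big)\sum e_i
\end{equation}

\begin{proposition}
We have $\ell\leq4$. If $\ell=4$ then, for one of the two shadings, $f_4$ has a nonzero subprojection of trace $O(\delta^2)$.
\end{proposition}

\begin{proof}
The function $\alpha\mapsto\Tr(g_\alpha)/d_\alpha$ is a central state \cite{bra}. By \cite{pva}, \cite{gjo}, it comes from a unit vector $\omega$ of weight zero in a Hilbert module over the affine annular category of $\mathcal P$. A circle labeled $\alpha$ around the hole multiplies $\omega$ by $\Tr(g_\alpha)$. So two plain circles multiply it by $t^2=\Tr(g_B)$, where $\delta/2\leq t<\delta$. In a hole of the other shading we place $\omega$, surrounded by one circle and divided by $t$. Put $\theta=t/\delta$.

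For $x\in\mathcal P_k$, let $\chi(x)$ be the value obtained by closing its $k$ strings around the equator of a sphere, with these vectors at the poles. Equivalent projections have the same value, and $\chi(f_j)=U_j(t)$.

Let $v_a$ be the diagram formed by $a$ nested arcs with the hole inside the innermost one, minus $\theta$ times the diagram with the hole just outside that arc. Direct evaluation gives:
$$\|v_a\|^2=(1-\theta^2)\delta^a,\qquad e_av_a=0,\qquad\|e_iv_a\|=\|v_a\|/\delta\quad(i\neq a)$$
By (\ref{gap}) we get $\|(1-f_{2a})v_a\|\leq2\sqrt a\,\|v_a\|/\delta$. Let $\hat x$ be the rotation of $x$ whose input consists of the $2a$ leftmost points. With $\Tr_l,\Tr_r$ denoting the closing of the first and of the last string, we have:
\begin{equation}\label{ann}
\langle\hat xv_a,v_{k-a}\rangle=\chi(x)-\theta\chi(\Tr_lx)-\theta\chi(\Tr_rx)+\theta^2\chi(\Tr_l\Tr_rx)
\end{equation}

Fix $a$ with $2\leq2a\leq\ell$, and let $D$ be the least trace of a nonzero subprojection of $f_{2a}$, over both shadings. If $x\in\mathcal P_\ell$ is orthogonal to $TL$, then all its cappings vanish. So $\hat x=\hat xf_{2a}$ has operator norm at most $\|x\|/\sqrt D$, and (\ref{ann}) gives:
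$$|\chi(x)|\leq(1-\theta^2)\delta^{\ell/2}\|x\|/\sqrt D$$

If $x\in\mathcal P_{\ell+1}$ is orthogonal to $TL$, then its double cappings vanish. So $\hat x(1-f_{2a})$ is supported on copies of the minimal projection $f_{2a-2}$, whose trace is at least $D/\delta^2$. This gives $\|\hat xv_a\|\leq(1+2\sqrt a)\|x\|\,\|v_a\|/\sqrt D$. The preceding estimate applies to $\Tr_lx$ and $\Tr_rx$, which have norm at most $\sqrt\delta\|x\|$. Thus:
$$|\chi(x)|\leq5\sqrt a\,(1-\theta^2)\delta^{(\ell+1)/2}\|x\|/\sqrt D$$

Since $f_\ell$ is not minimal, Frobenius reciprocity gives a projection $q\leq f_{\ell+1}$ equivalent to $f_{\ell-1}$. Take $x=q-(d_{\ell-1}/d_{\ell+1})f_{\ell+1}$. It is orthogonal to $TL$, and $\|x\|^2\leq\delta^{\ell-1}$. The Chebyshev recurrence shows that $U_{j+1}(t)/tU_j(t)$ is nondecreasing for $t\geq2$, so:
$$\chi(x)\geq(1-\theta^2)U_{\ell-1}(t)\geq(1-\theta^2)(\delta/3)^{\ell-1}$$

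We conclude that $D\leq25a\,9^{\ell-1}\delta^2$. For $\ell=4$ and $a=2$ this is the second assertion. For $\ell\geq5$ take $a=\lfloor(\ell-1)/2\rfloor\geq2$. Then $D=d_{2a}\geq(\delta/2)^{2a}$ and $\ell\leq2a+2$. This bounds $\delta$ independently of $\ell$, a contradiction.
\end{proof}

\section{Approximate crossings}

From now on the number of legs is bounded, and each leg is a constituent of a bounded power of $V$. We introduce a vocabulary which lets us treat such tensors like partitions.

Let $\Gamma$ be the closed group generated by $g$. For a set $I$ of legs, let $h_I$ be the action of $h\in\Gamma$ on these legs, and $p_I$ the range projection of $g_I-1$. Then $2\|p_Ix\|^2=\int_\Gamma\|h_Ix-x\|^2dh$.

\begin{definition}
Let $x\neq0$ be a tensor fixed by $g$.
\begin{enumerate}
\item Two legs $i,j$ are independent if $\|p_ip_jx\|^2=o(\eps)\|x\|^2$.
\item A set $I$ of legs is closed if $\|p_Ix\|^2=o(\eps)\|x\|^2$.
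\item Two legs are linked if they form a closed set.
\end{enumerate}
A subrepresentation of $V^k$ is full if all its constituents satisfy $\eps_\gamma\sim k\eps$.
\end{definition}

By Lemma 1.2 (2,3), $L$ is full. We will use the following facts about invariant tensors without further comment:
\begin{enumerate}
\item[(a)] If $x\approx y$ then $x,y$ have the same independent pairs and closed sets. This is Lemma 1.2 (1), applied to $x-y$.
\item[(b)] Complementary sets have the same $\|p_Ix\|$. A set whose legs are independent of all the remaining ones is closed. A single leg $V$ is never closed.
\item[(c)] For an interval $I$, the number $\|p_Ix\|^2/\|x\|^2$ is the weighted mean of the $\eps_\gamma$.
\item[(d)] A set of $k$ legs $V$ is pairwise independent exactly when $\|p_Ix\|^2\sim k\eps\|x\|^2$. Indeed, $\sum_{i\in I}p_i-p_I$ dominates each $p_ip_j$, and is at most twice their sum.
\item[(e)] If two legs $V$ are linked in $x$ and independent in $y$, then $\langle x,y\rangle=o(\|x\|\,\|y\|)$. This follows from $\eps\langle x,y\rangle=\langle p_ix,p_iy\rangle$.
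\end{enumerate}

An operator on $V^k$ has legs $1,\ldots,k,k',\ldots,1'$, so the leg opposite to $i$ is $(k+1-i)'$.

\begin{lemma}
Let $T\subset V^k$ be full, with $k\geq2$ and $d_T\sim n^k$. Let $\mathcal E\neq\mathbb C$ be an invariant unital $*$-subalgebra of $End(T)$ on which $g$ acts trivially. Assume that in its traceless elements any two legs which are not opposite are independent. Then $\mathcal E$ is spanned by $P_T$ and by a self-adjoint unitary $\sigma$ of $T$, of trace $o(n^k)$, which links opposite legs.
\end{lemma}

\begin{proof}
For $x\in\mathcal E$, the partial trace of $x^*x$ over the last $k-1$ factors is scalar, by Lemma 1.3. So $\|xp_1\|^2=\eps\|x\|^2$. Let $q\in\mathcal E$ be a projection of trace $sd_T$, with $0<s\leq1/2$. As in Proposition 2.1, we have $\|p_kqp_1\|^2\leq\|p_1qp_1\|\,\|p_kqp_k\|$. The hypothesis, applied to $q-sP_T$, turns this into:
$$(1-o(1))s(1-s)\leq(s+o(\sqrt s))^2$$
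Hence $s\to1/2$, and $\mathcal E$ is $\mathbb C^2$ or $M_2$. In the second case take anticommuting self-adjoint unitaries $x,y$. Each of $x,y,xy$ links opposite legs, so $p_1xy\approx xyp_1\approx p_kxy$. This contradicts the fullness of $T$.
\end{proof}

We extend $\sigma$ by zero on $T^\perp$. It acts on other tensors as a crossing would.

\begin{lemma}
Assume in addition that the constituents of $T$ have dimension $\asymp n^k$. Let $x$ be an invariant tensor with $P_Tx\approx x$, on some interval of $k$ legs. Then $\|\sigma x\|\sim\|x\|$, and the independent pairs and closed sets of $\sigma x$ are those of $x$, with this interval reversed.
\end{lemma}

\begin{proof}
We may assume $P_Tx=x$ and $\|x\|=1$. The density on the interval then has operator norm $O(n^{-k})$. For a subset $I$ of the interval, with reversal $I'$, we get:
$$\int_\Gamma\|(h_{I'}\sigma-\sigma h_I)x\|^2dh\leq O(n^{-k})\int_\Gamma\|h_{I'}\sigma-\sigma h_I\|^2dh=o(\eps)$$
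The same estimate holds for products of the projections $p_i$ in place of $h_I$.
\end{proof}

\section{The permutation case}

Here $\delta^2=n+1$ and $\mathcal P_3=TL_3$, so $\ell=4$. We call \emph{reduced} the elements of $\mathcal P_k$ killed by all cappings. They are the vectors of $Fix(V^k)$ in which any two adjacent legs lie in $L$. In particular, their adjacent legs are independent.

The reduced tensors with four legs are the traceless elements of $End_G(L)$. By Lemma 4.2 they are the multiples of one unit vector $R$, and $L=L_+\oplus L_-$, with dimensions $d_\pm\sim n^2/2$.

\begin{lemma}
There is no nonzero reduced tensor with five legs.
\end{lemma}

\begin{proof}
Let $y$ be obtained by applying $\iota$ to the first leg of $R$. Its legs $3,5$ are linked, and its density on the legs $2,3$ is at most $3/n^2$. So Lemma 4.3 applies, and $y'=\sigma_{23}y$ has the closed sets $\{2,5\}$ and $\{1,3,4\}$. In particular $\|p_{\{3,4\}}y'\|^2\sim\eps$. If $w_0,w_1,w_2$ are the weights of $\mathbb C,\iota V,L$ on the legs $3,4$, this says $w_1+2w_2\to1$, that is, $w_2-w_0\to0$. On the component corresponding to $\mathbb C$ we have $p_1=p_{\{2,5\}}$, so $w_0\to0$. Hence $w_2\to0$.

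Now let $x$ be a reduced unit vector. We have just shown that $\langle\sigma_{23}x,y\rangle\to0$. Also $\sigma_{23}x\perp TL$, because $x$ is orthogonal to the annular consequences of $\mathcal P_4$. The invariant tensors with legs $1,2$ in $S$ are spanned by $y$ and by elements of $TL$ orthogonal to $y$. So the legs $1,2$ of $\sigma_{23}x$ are independent, and therefore so are the legs $1,3$ of $x$. By rotation, all legs of $x$ are independent, which is impossible.
\end{proof}

\begin{lemma}
There is a self-adjoint unitary $\tau\in End_G(B\otimes B)$, natural in each variable with respect to $TL$, which restricts to $P_S\pm\sigma$ on $V^2$.
\end{lemma}

\begin{proof}
The vector $R$ has at most 10 independent annular consequences in $\mathcal P_5$, so $\dim\mathcal P_5\leq42+10$. The vertices of depth 1 and 3 of the principal graph contribute $5^2+5^2$. Each of $L_\pm$ has neighbors of depth 5, of total dimension $\sim\delta^5/2$. So there are exactly two vertices of depth 5, each of dimension $\sim\delta^5/2$.

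By Proposition 3.1, the dual graph has a vertex $A$ of depth 4 and of dimension $O(\delta^2)$. It is too small to have a neighbor of depth 5. In other words, $A$ is an equivariant $B$-bimodule which is isomorphic to $f_3$ as a left module. Thus $B\otimes B\simeq B\oplus B\oplus A$ as left modules. Transport the right action from the second space to the first, call it $\triangleleft$, and set:
$$\tau(a\otimes b)=(1\otimes a)\triangleleft b$$

The isomorphism $f_3\simeq A$ is a normalized rotation of $P_A$. So $\tau$ is obtained from $P_A$ by applying annular tangles and adding an element of $TL$, with coefficients depending only on $\delta$. The component of $P_A$ in $TL$ is $(d_3/\delta d_4)f_4$. For $S_{n+1}$ the same construction produces the flip. Hence $\tau$ is the sum of a multiple of $R$ and of the $TL$ component of the flip. In particular $\tau$ is the flip on $1\otimes B$ and $B\otimes1$, it preserves $V^2$, it is the identity on $S$, and its trace on $L$ is $-1$.

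With $\tr$ the invariant state of $B$, it follows that $\tau$ is unitary:
$$\langle\tau(a\otimes b),\tau(a'\otimes b')\rangle=\langle\tau(a\otimes bb'^*),1\otimes a'\rangle=\tr(bb'^*)\langle a,a'\rangle$$
Its eigenvalues $z_\pm$ on $L_\pm$ satisfy $z_+d_++z_-d_-=-1$. Since $d_++d_-=n^2-n-1$ is odd, the triangle inequality forces $\{z_+,z_-\}=\{1,-1\}$. So $\tau^2=1$.

The fact that $\triangleleft$ is an action says that $\tau$ is natural for the multiplication, in one variable. Taking inverses and adjoints gives the remaining naturality relations.
\end{proof}

Recall that a tensor functor is dominant if each object embeds into one in its image.

\begin{proposition}
There is a dominant unitary tensor functor $Rep(S_{n+1})\to Rep(PG)$, mapping $\mathbb C^{n+1}$ to $B$, which is onto $\mathcal P_k$ for $k\leq6$.
\end{proposition}

\begin{proof}
We first prove that $D=\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2$ vanishes. By naturality $D$ is reduced, and rotating it by one leg changes its sign. We also have $\tau_1D=-D\tau_2$ and $\tau_2D=-D\tau_1$. Each pair of adjacent legs is equal to, or disjoint from, the pair acted on by $\tau$ on one side of the first identity. So $\tau_1D$ is reduced too.

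Assume $D\neq0$. By Lemma 4.3 and rotation, its legs at distance 1 or 2 are independent, so opposite legs are linked. Put $c=\tau_1\tau_2$ on $V^3$. The range of $D$ is stable under $\tau_1,\tau_2$, so Lemma 4.3 shows that $Z=\tau_1\tau_2\tau_1D=1-c^3$ links each $i$ with $i'$. Two adjacent linked legs give weight $1-o(1)$ to $\mathbb C$. Using this three times we get $Z\approx\tr(Z)1$, where $\tr$ is the normalized trace. But $\tr(Z)$ is real and $\tr(Z^*Z)=2\tr(Z)$. Hence $c^3\approx-1$, that is:
$$c\tau_1\approx-\tau_2c$$

On $V^4$ let $c'=(1\otimes c)(c\otimes1)$, so that $c'(1\otimes\iota)=(\iota\otimes1)c$ by naturality. Applying the above relation twice gives:
$$(\iota\otimes1)c\tau_1=c'\tau_1(1\otimes\iota)\approx\tau_3c'(1\otimes\iota)=(\iota\otimes1)\tau_2c$$
Indeed, with $X=c\tau_1+\tau_2c$ the two errors are, up to unitaries, $(X\otimes1)(1\otimes\iota)$ and $(1\otimes Xc^{-1})(\iota\otimes1)$. They have norm $\|X\|$, because the partial traces of $\iota\iota^*$ equal 1. We obtain $c\tau_1\approx\tau_2c$, a contradiction.

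Thus $\tau$ is a symmetry on the category generated by $\tau$ and $TL$, and $B$ is a commutative special Frobenius algebra of dimension $n+1$ in it. Its diagrams compose as partitions do, and have the same scalar products as for $S_{n+1}$. This gives the functor. If $k\leq6$ were the first degree where it is not onto, the orthogonal complement of the image would be reduced and stable under the $\tau_i$. By Lemma 4.3 all legs of its elements would be independent, which is impossible.
\end{proof}

\section{The orthogonal case}

Here $m\geq n^2/3$. We denote by $H_j\subset V^j$ the range of $f_j$.

\begin{lemma}
For fixed $j$, the representation $V^j$ has bounded length. Each constituent $\alpha$ has an integer height $h\geq0$, with $d_\alpha\asymp n^h$ and $\eps_\alpha=(h+o(1))\eps$. Tensoring with $V$ on either side changes heights by $\pm1$, and $h=0$ exactly when $g_\alpha=1$.
\end{lemma}

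\begin{proof}
We argue by induction. For a constituent $\gamma\subset\alpha V$, consider the corresponding unit tensor $x\in Fix(\alpha V\bar\gamma)$. Lemma 1.2 gives $\eps\leq\|p_1p_2x\|^2+\|p_2p_3x\|^2$ and
$$\|p_1p_2x\|^2=O\Big(\eps^2+\eps\sqrt{d_\alpha/nd_\gamma}\Big)$$
together with the same bound for the other term, with $\alpha,\gamma$ exchanged. Since $1/n\leq d_\gamma/d_\alpha\leq n$, this ratio has order $n$ or $1/n$. In the first case Lemma 1.2 (2) gives $\eps_\gamma=\eps_\alpha+\eps+o(\eps)$, and the second case is symmetric. There are $O(1)$ constituents of the first kind. The displayed bound, applied to the sum of those of the second kind, shows that this sum has dimension $O(d_\alpha/n)$. Finally, $h=0$ gives $r_\alpha=o(1)$.
\end{proof}

Let $k\geq1$ be minimal such that $H_{2k}$ has a constituent of height 0. Then $2\leq k\leq\ell\leq4$. Since $End(H_j)\simeq H_0\oplus H_2\oplus\ldots\oplus H_{2j}$, the representations $H_j$ with $j<k$ are irreducible.

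\begin{lemma}
We have $k\in\{2,3\}$, and $H_k$ is full. The height $0$ part of $H_{2k}$ is a one-dimensional representation $\beta$ with $\beta^2=1$, spanned by a traceless self-adjoint $R\in End(H_k)$ which links opposite legs.
\end{lemma}

\begin{proof}
Assume that $H_k$ has a constituent $A$ of height $k-2$, so that $k\geq3$. In the tensor which embeds $A$ into $V^k$, the legs $1$ and $k$ are independent of $2,\ldots,k-1$, because $H_{k-1}$ is full. They are also independent of the leg $\bar A$, by Lemma 1.2 (2). So $P=P_A$ links $1$ with $k$, and $1'$ with $k'$.

Let $P^{(i)}$ be $P$ acting on the factors $i,\ldots,i+k-1$ of $V^{2k-2}$, and let $x=P^{(1)}\ldots P^{(k-1)}$. The partial traces of $P$ over its first and last factors equal $cf_{k-1}$, with $c=d_A/d_{k-1}$. Hence $\|x\|^2=c^{k-2}\|P\|^2$. In the same way, replacing one factor $P$ by any operator $y$ gives a squared norm at most $c^{k-2}\|y\|^2$. So the links of the factors can be used inside $x$.

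For $k=3$ and $h\in\Gamma$, write $h^{\otimes4}x=P^{(1)}h_1h_3\cdot h_2h_4P^{(2)}$. This shows that the set $I$ of output legs of $x$ is closed. For $k=4$ we absorb $h_1h_4$ into $P^{(1)}$, $h_2h_5$ into $P^{(2)}$, and $h_3h_6$ into $P^{(3)}$. Up to an error of mean square $o(\eps)\|x\|^2$, we obtain:
$$h^{\otimes6}x=P^{(1)}(h_3P^{(2)}h_3^{-1})P^{(3)}$$
Put $s=\|p_2Pp_2\|^2/\eps\|P\|^2$. In $P$ the set $\{2,3,2',3'\}$ is closed, the legs $2,3$ are independent, and $\|p_3Pp_2\|^2\leq\|p_2Pp_2\|\,\|p_3Pp_3\|$. So $1\leq s+\sqrt s+o(1)$, whence $s\geq1/3$. Therefore:
$$\frac{\|p_Ix\|^2}{\|x\|^2}\leq\frac{\|p_{\{2,2'\}}P\|^2}{\|P\|^2}+o(\eps)\leq\Big(\frac53+o(1)\Big)\eps$$

In both cases the range of $x$ contains a constituent of height 0, since the heights in $V^{2k-2}$ are even. This range lies in $H_k\otimes V^{k-2}$, so it is orthogonal to the noncrossing pairings. That contradicts the minimality of $k$. Thus $H_k$ is full, and Proposition 3.1 excludes $k=4$.

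Let now $\beta\subset H_{2k}$ have height 0, and consider the corresponding tensor in $Fix(\bar\beta V^{2k})$. Any $k$ consecutive legs among $1,\ldots,2k$ lie in $H_k$, so they are independent. Since $p_\beta=0$, facts (b) and (d) give the same for the complementary $k$ legs $V$. Thus legs which are not opposite are independent. The height 0 part has bounded dimension, so this holds for each of its vectors. We conclude by applying Lemma 4.2 to the height 0 part of $End(H_k)$.
\end{proof}

Let $\sigma$ be the resulting self-adjoint unitary of $H_k$. If $\beta\neq1$ then $R^2$ is scalar on $H_k$, and we take $R=\sigma\in Hom_G(\beta H_k,H_k)$. Applying $\sigma$ to an invariant tensor then creates an additional leg $\beta$, on the left of the interval. The next three lemmas exclude this case.

\begin{lemma}
We have $V\beta\simeq\beta V$.
\end{lemma}

\begin{proof}
Assume $\beta\neq1$. Surround $R\in Fix(V^{2k}\beta)$ by an arc. The two ends of the arc are linked, and independent of the other legs. Move the left end across the $2k$ legs of $R$, by applying $\sigma$ to it and to the next $k-1$ legs, repeatedly. At each step these $k$ legs are independent, so Lemma 4.3 applies. We end with a closed interval $V\beta V$, which must have a constituent $\beta'$ of height 0. By Lemma 1.3 we get $V\beta\simeq\beta'V$ and $\beta'\neq1$. Rotating $R$ gives $Fix(\beta'V^{2k})\neq0$, so $\beta'=\beta$.
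\end{proof}

Let $J$ be a unitary of $V$ implementing this isomorphism, with $J^2=1$, and with $J=1$ if $\beta=1$. It commutes with $g$, and its tensor powers preserve the semicircle and $R$ up to signs. Rotating $R$ by one leg, with $J$ used to move $\beta$, therefore multiplies it by a $4k$-th root of unity. We may take all these constants independent of $n$.

Let $\mathcal E(\alpha)=End_G(\alpha)+Hom_G(\beta\alpha,\alpha)$, viewed as an algebra of operators on $\alpha$, and set $\sigma_i=J^{\otimes(i-1)}\otimes\sigma\otimes1\in\mathcal E(V^j)$. Let $T_j\subset H_j$ be the sum of the constituents of $V^j$ occurring neither in $V^{j-2}$ nor in $\beta V^{j-2}$. It is stable under the $\sigma_i$, and has dimension $\sim n^j$. To $\sigma_i$ we attach the transposition $(i,i+k-1)$. These transpositions generate a group $\mathfrak S_j$, which is $S_j$ for $k=2$, and the group of parity-preserving permutations for $k=3$.

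\begin{lemma}
The representation $T_j$ is full. Choosing one word in the $\sigma_i$ for each element of $\mathfrak S_j$ gives an asymptotically orthogonal basis of $\mathcal E(T_j)$. Two words with the same permutation are asymptotically proportional.
\end{lemma}

\begin{proof}
The $\sigma_i$ can bring any two legs of $T_j$ into an interval of length $k$, so fullness follows from Lemma 4.3. Words with different permutations are asymptotically orthogonal, by Lemma 4.3 and fact (e). It remains to prove $\dim\mathcal E(T_j)\leq|\mathfrak S_j|$.

For each $i$ in the orbit of $j$, choose a word $w_i$ which moves the input leg $i'$ to position $j'$. Let $x\in\mathcal E(T_j)$ lie in one of the two summands, and assume that each $xw_i$ has zero partial trace over the last factor. Since $H_2$ is full, the leg $j$ of $x$ is then independent of all these legs $i'$. It is also independent of the other output legs.

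If $k=3$, the remaining input legs can be moved to position $(j-1)'$, at distance 2 from $j$. Legs at distance 2 are always independent in this case. Indeed $V^3=2V\oplus H_3$, where $H_3$ is full, and $p_1p_3$ has mean $O(\eps^2)$ on $2V$.

So the leg $j$ is independent of all the others, and $x=0$. The partial traces above lie in $\mathcal E(T_{j-1})$, and the bound follows by induction.
\end{proof}

\begin{lemma}
We have $\beta=1$.
\end{lemma}

\begin{proof}
Assume $\beta\neq1$. Put $j=2k-1$ and $z=\sigma_1\sigma_k$. We will show that an eigenspace of $t=z+z^*$ on $T_j$ has non-integral dimension.

(1) \emph{The operator $t$ has at most two eigenvalues.} By Lemma 6.4, $z^3$ is asymptotically scalar on $T_j$. The scalar is $\pm1$, because $z$ is conjugate to $z^*$. The estimate holds in operator norm, by Lemma 6.1. For $k=2$, the 6-dimensional algebra $\mathcal E(T_3)$ is generated by two involutions, so it is $\mathbb C^2\oplus M_2$. Here $t$ is central, and takes the same value $t_0=\pm2$ on both characters.

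For $k=3$, put $b_1=\sigma_1\sigma_2$ and $b_2=1\otimes b_1$, so that $z=b_1b_2$. On $T_4$ the unitary $b_1$ has two eigenvalues, and is conjugate to its inverse. So either $b_1^2=1$, or $b_1+b_1^*$ is a scalar $\eta=o(1)$. The algebra $End_G(T_5)$ has dimension 6 and is generated by $b_1,b_2$, so it is again $\mathbb C^2\oplus M_2$. On $M_2$ we have $\det z=1$, so $t$ is scalar there. On both characters it takes the same value $t_0\in\{2,-2,\eta^2-2\}$.

(2) \emph{Traces on $V^j$.} We have $\Tr(z)=0$, since cappings kill $R$. The density of $R$ on the interval $1',\beta,1$ is a multiple of the projection orthogonal to $J$. Therefore, for $y\in M_n$, the partial trace of $R(y\otimes1)R$ over the last $k-1$ factors is:
$$\frac{d_k}{n^2-1}\Big(\Tr(y)1-\frac1nJyJ\Big)$$
It follows that $\Tr(z^2)=\pm d_k^2/n(n^2-1)\sim\pm n^{j-2}$.

(3) \emph{Traces on $T_j$.} Let $\Lambda$ be the ring of rational functions of $n$ whose numerator and denominator have algebraic integer coefficients, the denominator being monic. An element of $\Lambda$ tending to 1 is invertible. We claim that the traces $a_i$ of $z^i$ on $T_j$ satisfy:
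$$a_0,a_1,a_2,t_0\in\Lambda,\qquad a_1=o(n^{j-2}),\qquad a_2\sim\pm n^{j-2},\qquad t_0^2=4+O(n^{-4})$$

The space $Hom_G(\beta V,V^j)$ is spanned by a rotation $\zeta$ of $R$. Since $R^2=f_k$, the vectors $\sigma_1\zeta$ and $\sigma_k\zeta$ are roots of unity times two consecutive rotations of $f_k$. So $z\zeta=\kappa\zeta$, where $\kappa$ is a root of unity divided by $d_{k-1}$. On $Hom_G(V,V^j)$ the operator $z$ factors through $\mathbb C\zeta$, and its only nonzero eigenvalue is $\bar\kappa$. This proves the claim for $k=2$. For $k=3$, the same computation for $b_1$ on the copies of $H_2,\beta H_2$ in $V^4$ gives $\eta\in\Lambda$ and $\eta=O(n^{-4})$.

For $k=3$ there remain the copies of $H_3$ in $H_2VH_2=2V\oplus2H_3\oplus H_5$, the space on which $z$ is supported. From $H_4=\beta H_2\oplus T_4$ we get $\dim End_G(H_4)=3$, so $H_3$ occurs twice in $H_5$. Thus $M=Hom_G(H_3,H_2VH_2)$ has dimension 4. On $M$ we have $z=uu'$, where $u\xi=\sigma_1\xi R$ and $u'\xi=\sigma_3\xi R$. These are self-adjoint partial isometries. Their kernels are spanned by unit vectors $\xi,\xi'$, obtained by inserting a semicircle in positions $2,3$ and $3,4$ respectively.

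Consider the Gram matrix of $\xi,\xi',u\xi',u'\xi$. Expanding $f_2$ and $f_3$, we find that its nonzero off-diagonal entries are, up to roots of unity:
$$\langle\xi,\xi'\rangle=\frac n{n^2-1},\qquad\langle\xi,u'\xi\rangle,\ \langle\xi',u\xi'\rangle=\frac1{n^2-1},\qquad\langle u\xi',u'\xi\rangle=\frac n{(n^2-1)^2}$$
So this matrix has entries in $\Lambda$, and tends to the identity. The span of $\xi,\xi',u\xi'$ is stable under $u$, and $u=\pm1$ on its orthogonal line; similarly for $u'$. Hence the matrices of $u,u'$ have entries in $\Lambda$. In the limit $z$ acts by $\xi\mapsto\pm u'\xi\mapsto0$ and $u\xi'\mapsto\pm\xi'\mapsto0$. Thus $H_3$ contributes $o(n^3)$ to both traces, and the claim is proved.

(4) \emph{Conclusion.} The rank of $t-t_0$ on $T_j$ is:
$$\frac{(\Tr(t-t_0))^2}{\Tr((t-t_0)^2)}=\frac{(2a_1-t_0a_0)^2}{6a_0+b},\qquad b=2a_2-4t_0a_1+(t_0^2-4)a_0\sim\pm2n^{j-2}$$
Clear a common monic denominator, and fix a valuation above 3. The numerator has leading coefficient 4, so all its roots are integral. The denominator has leading coefficient 6 but nonzero reduction, because of $b$, so one of its roots is not integral. The quotient is therefore not a polynomial. But a rational function taking integer values at infinitely many integers is a polynomial, a contradiction.
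\end{proof}

We can now identify the planar subalgebra $\mathcal Q\subset\mathcal P$ generated by $R$. We use two classification theorems for subfactor planar algebras:
\begin{enumerate}
\item Assume that $\mathcal Q$ is generated by $\mathcal Q_2$, of dimension 3, and that the products $x_1y_2z_1$ and $x_2y_1z_2$ of 2-boxes span the same space. Then $\mathcal Q$ is Fuss--Catalan, or BMW, or belongs to a series of modulus $i(q+q^{-1})/(q-q^{-1})$, with $q$ a root of unity \cite{liu}.
\item Assume that $\delta>2$ and that $\mathcal Q$ is generated by an uncappable 3-box $R$. Assume also Thurston's relations: for both shadings, $R_1R_2$ is a nonzero multiple of $R_2R_1$ modulo diagrams with at most one box. Then $\mathcal Q$ is the planar algebra of quantum $SU_N$, with $N\geq3$, and $q\geq1$ or $q$ a root of unity \cite{jlr}.
\end{enumerate}

\begin{proposition}
For some $K\in\{PO_n,PSp_n,PU_n\}$ there is a dominant unitary tensor functor $Rep(K)\to Rep(PG)$, mapping $M_n$ to $M_n$ and keeping its constituents irreducible.
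\end{proposition}

\begin{proof}
Let $k=2$. Modulo the basic construction ideal, Lemma 6.4 gives bases of $\mathcal P_3$ containing either $\sigma_1\sigma_2\sigma_1$ or $\sigma_2\sigma_1\sigma_2$. So (1) applies. The Fuss--Catalan algebra has a nontrivial biprojection, which primitivity excludes. In the last series the modulus is the cotangent of a rational multiple of $\pi$, hence not an integer $n\geq2$.

So $\mathcal Q$ is BMW, with parameters satisfying $\rho-\rho^{-1}=\nu(q-q^{-1})$, where $\nu=\pm n-1$. Assume $q\neq\pm1$. Unless $q$ is a root of unity or $\rho=\pm q^N$, the BMW trace is nondegenerate \cite{wen}, which would give $(2j-1)!!\leq n^{2j}$ for all $j$. In either case $q$ is an algebraic unit. With $D=\Tr(\sigma)$, the trace of the sum of the two crossings gives $(q+q^{-1})D=\pm(\rho+\rho^{-1})\nu$. Hence:
\begin{equation}\label{q}
(q-q^{-1})^2=\frac{4(D^2-\nu^2)}{\nu^4-D^2}
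\end{equation}
This is a rational algebraic integer, and it tends to 0 because $D=o(n^2)$. So $q=\pm1$, and $\mathcal Q$ is the Brauer planar algebra of parameter $\pm n$, that of $O_n$ or $Sp_n$. In the second case $n$ is even, since otherwise the traces $\binom nj-\binom n{j-2}$ would become negative.

Let $k=3$. Lemma 6.4 gives $\dim\mathcal P_4=2^2+4^2+4=24$. The 8 annular consequences of $R$ are independent \cite{jo1}, so the uncappable 4-boxes form a plane. The adjacent legs of $R_1R_2$ are independent, so by (\ref{gap}) it lies asymptotically in this plane. Its rotation by one leg links different pairs, so the two give an asymptotically orthogonal basis. Its rotation by two legs is a multiple of $R_2R_1$, hence asymptotically proportional to $R_1R_2$.

The rotation by two legs is thus asymptotically scalar on the plane. Having order dividing 4, it is scalar, and this gives Thurston's relations. By (2) we have $n=[N]_q$, so $q$ is an algebraic unit. The two new projections of $\mathcal Q_3$ have traces differing by $nD$, where $D=n(q^N+q^{-N})/(q+q^{-1})$. So $D$ is rational and $o(n^2)$, and (\ref{q}) holds with $\nu=n$. Again $q=1$, and $\mathcal Q$ is the planar algebra of $U_n$.

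In all cases $\mathcal Q_2=\mathcal P_2$, and the inclusion $\mathcal Q\subset\mathcal P$ gives the functor.
\end{proof}

\section{Subgroups of twists}

Let $F:Rep(K)\to Rep(PG)$ be the functor from Proposition 5.3 or 6.6, and let $\Phi\lambda$ be the Hilbert space underlying $F\lambda$. The existence of $F$ means that $PG$ is a quantum subgroup of a twist of $K$. Such a subgroup need not be a twist of a subgroup, so a further argument is required.

By \cite{nya}, the category of dominant unitary tensor functors on $Rep(K)$ is equivalent to that of braided-commutative Yetter--Drinfeld $K$-algebras. For $F$ and $\Phi$ these algebras are:
$$\mathcal A=\bigoplus_\lambda\bar\lambda\otimes Fix(F\lambda)\ \subset\ \mathcal B=\bigoplus_\lambda\bar\lambda\otimes\Ph\lambda$$
The group $K$ acts ergodically on $\mathcal B$, and the invariant state $\varphi$ is a trace \cite{hoe}. The Hopf algebra $\mathcal O(K)$ acts too, by an action $\triangleright$ which preserves $\mathcal A$. We need three standard properties:
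\begin{enumerate}
\item The action $\triangleright$ is implemented by conjugation with unitary matrices over $\mathcal B$. It extends to a $*$-representation of $C(K)$ on $L^2(\mathcal B)$, covariant for conjugation.
\item We have $ab=\sum b_{(0)}(b_{(1)}\triangleright a)$, where $b\mapsto\sum b_{(0)}\otimes b_{(1)}$ describes the action of $K$.
\item The character $\chi_\mu$ acts on the multiplicity space $\Phi\lambda$ by the partial trace over $\Phi\mu$ of ${\rm flip}\circ\Phi(c_{\mu\lambda})$, where $c$ is the symmetry of $Rep(K)$.
\end{enumerate}

The elements with spectral support $\{1\}\subset K$ form central subalgebras $\mathcal A_1=\mathcal O(K/H)$ and $\mathcal B_1=\mathcal O(K/\Sigma)$, for certain closed subgroups $H,\Sigma$. The functor $F$ factors through the restriction to $H$, and $Rep(H)\to Rep(PG)$ is an equivalence when $\mathcal A=\mathcal A_1$.

The next result does not use $g$. For $SU_2$ its analogue follows from Wassermann's work \cite{was}; see \cite{ege} for related questions on twists of algebraic groups.

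\begin{proposition}
For $K=PO_n,PSp_n,PU_n$, the group $\Sigma$ does not contain the identity component $K^0$.
\end{proposition}

\begin{proof}
The joint spectrum of the characters on $\Phi\lambda$ is a finite multiset of conjugacy classes of $K$. Let $\nu_\lambda$ be its counting measure, and extend this notation additively to the ring $R(K)$ of virtual characters. The mass of $\nu_f$ at 1 is $\int_\Sigma f$. From (3) and $c_{\lambda\mu}=c_{\mu\lambda}^*$ we get the reciprocity law:
$$\nu_f(f')=\overline{\nu_{f'}(f)}$$

Let $T$ be a maximal torus. The group $W=N_K(T)/T$ acts faithfully on it. For $\eta\in\widehat T$ let $m_\eta\in R(K)$ be equal to $\sum_{w\in W}w\eta$ on $T$, and to zero outside $K^0$. Set $\Pi(f)(\eta)=\nu_{m_\eta}(f)$. By reciprocity, $\Pi(f)$ is an integer combination of evaluations at points of $T$. So we have an additive map
$$\Pi:R(K)\to\mathbb Z[T]$$
where the group ring is viewed as a ring of functions on $\widehat T$. The coefficient of 1 in $\Pi(f)$ is $|W|\int_\Sigma f$.

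Call a conjugacy class generic if it contains an element with centralizer $T$. By (1) and Mackey's imprimitivity theorem, the spectral subspace of $L^2(\mathcal B)$ at such a class is induced from a representation $X$ of $T$. The mass of $\nu_\lambda$ at this class is therefore $\dim Hom_T(\bar\lambda,X)$. Since $m_\eta$ restricts to a genuine character of $T$, the measure $\nu_{m_\eta}$ is nonnegative on the generic classes.

The non-generic points of $T$ form the finitely many proper subgroups $T^w$, with $w\neq1$. For each one choose a nontrivial character $\zeta_w$ which is trivial on it. Multiply together all the $W$-conjugates of the functions $|1-\zeta_w|^2$, and induce from $K^0$ to $K$. We obtain a nonzero $f_0\geq0$ in $R(K)$, vanishing outside the generic classes.

Fix $f\in f_0^2R(K)$. For each $\eta$, let $s_j(\eta)$ be the $j$-th elementary symmetric function of the values of $f$ on the generic part of the multiset $\nu_{m_\eta}$. By Newton's identities $j!s_j$ is an integer polynomial in the $\Pi(f^i)$, so it belongs to $\mathbb Z[T]$. The values of $f_0$ on this multiset have sum $\Pi(f_0)(\eta)$, which is bounded in $\eta$. Hence $|s_j|\leq C^j/j!^2$ for some constant $C$. By Parseval, an element of $\mathbb Z[T]$ of supremum norm less than 1 is zero. So $s_j=0$ for all $j$ beyond some $N$.

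Let $l>N$ be a prime. The difference $\Pi(f^l)-\Pi(f)^l$ is $l$ times an integer polynomial in the $s_j$, whose denominators are prime to $l$. Also $f^l\equiv\psi^lf$ modulo $lR(K)$, where $\psi^lf(x)=f(x^l)$. Thus:
$$\Pi(\psi^lf)\equiv\Pi(f)^l\pmod{l\,\mathbb Z[T]}$$
For $l$ large, the coefficients of 1 in $\Pi(f)^l$ and in $\Pi(f)$ are congruent modulo $l$.

Assume now $\Sigma\supset K^0$. For $l$ large, the coefficients of 1 in $\Pi(f)$ and $\Pi(\psi^lf)$ are the same positive multiple of $\int_{K^0}f$ and of $\int_{K^0}\psi^lf$. By Weyl's integration formula the latter integral equals $\int_Tf$. A congruence valid for all large primes is an equality, so $\int_{K^0}f=\int_Tf$ for all $f\in f_0^2R(K)$. This forces the Weyl density on $T$ to be constant, which is absurd.
\end{proof}

\begin{proposition}
We have $Rep(PG)\simeq Rep(H)$. Moreover $H\supset A_{n+1}$ in the permutation case, and $H\supset K^0$ in the orthogonal case.
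\end{proposition}

\begin{proof}
(1) Let $K=S_{n+1}$. By Proposition 5.3, $H$ and $K$ have the same invariants in degree 6. So $H$ is 6-transitive, and contains $A_{n+1}$ \cite{cam}. By \cite{dav}, $\mathcal A$ is induced from a twisted group algebra of a normal subgroup $N\subset H$. Hence $\dim C(PG)=|K|/\dim\mathcal A=|H/N|$. This number exceeds 2, so $N=1$ and $\mathcal A=\mathcal A_1$.

(2) In the orthogonal case the $K$-constituents of $M_n$ remain irreducible under $H$. One of them is the complexified Lie algebra of $K$, so either $H\supset K^0$ or $H$ is finite.

Assume that $H$ is finite. We use the classical device of averaging over Galois conjugates, which goes back to Burnside and Blichfeldt. Here $PG$ is finite, so $g$ has finite order, and $a=n-\Tr(g)$ is a cyclotomic integer with all its conjugates in $(0,2r]$. Taking the trace of $g$ defines a character of $R(H)$. So there is $h\in H$ whose lifts to $U_n$ satisfy $|\Tr(h)|=n-a$. For $x\in H$ consider the cyclotomic integer:
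$$y(x)=\Tr(xhx^{-1}h^{-1})-n+2a$$
The traceless part of $h$ has squared norm at most $2a$. By Schur orthogonality, $y$ has mean $a^2/n$ and variance at most $4a^2/m$. Thus:
$$\int_H|y|^2\leq\frac{4r^2+12}n\int_Hy$$
The same holds for every Galois conjugate of $y$. But for a cyclotomic integer, the average of $|y|^2$ over the conjugates is either 0 or at least 1, hence at least the average of $|y|$. This contradicts $r^2=o(n)$.

(3) So $H\supset K^0$, and it remains to prove $\mathcal A=\mathcal A_1$. The action $\triangleright$ commutes with multiplication by $\mathcal B_1$, so each $a\in\mathcal A$ has a joint spectral measure on $K\times K/\Sigma$. By braided commutativity and the centrality of $\mathcal B_1$, it is supported on the pairs $(x,\xi)$ with $x\xi=\xi$.

The value of this measure on $f\otimes b$ is $\varphi(ba')$, where $a'=a^*(f\triangleright a)\in\mathcal A$. We can replace $a'$ by its component in $\mathcal A_1$, which is fixed by $K^0$. So the measure is $K^0$-invariant in the second variable, and each $x$ occurring in its support fixes a whole $K^0$-orbit of $K/\Sigma$. The pointwise stabilizer of this orbit is normalized by $K^0$, and does not contain $K^0$, by Proposition 7.1. Since $K^0$ is simple with trivial centralizer, this stabilizer is trivial. Hence $x=1$, and $a\in\mathcal A_1$.
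\end{proof}

\section{Classification}

We can now put everything together.

\begin{theorem}
There is an absolute constant $C$ with the following property. Let $G\subset O_n^+$ be primitive, and assume that it contains $g\in O_n$ with $g\neq1$ and $n\geq C\,{\rm rank}(g-1)^5$. Then $PG$ is monoidally equivalent to one of the following:
\begin{enumerate}
\item $PO_n^+,S_{n+1}^+$: the free quantum groups.
\item $PU_n,PO_n,PSO_n,PSp_n$: the projective classical groups, the last for $n$ even.
\item $S_{n+1},A_{n+1}$: the symmetric and alternating groups.
\end{enumerate}
All these cases occur, with ${\rm rank}(g-1)\leq2$.
\end{theorem}

\begin{proof}
If no constant worked, there would be a sequence of counterexamples with $r^5/n\to0$. By section 2 we may assume that they all belong to the orthogonal case, or all to the permutation case. If $\mathcal P=TL$ we obtain (1). Otherwise Propositions 5.3, 6.6 and 7.2 give (2) or (3) along a subsequence, a contradiction.

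As for the examples, take $O_n^+,O_n^*,O_n,SO_n$, and $S_{n+1}^+,S_{n+1},A_{n+1}$ acting on the vectors of sum zero. Finally, the construction of \cite{bdu} attaches to $Sp_n\subset U_n$ a subgroup of $O_n^*$ with projective version $PSp_n$. It contains $Sp_n\cap O_n\simeq U_{n/2}$, hence a plane rotation.
\end{proof}

Let us spell out what this says in the setting of \cite{bcs}, where $V$ may be reducible. The hyperoctahedral alternative reappears, now with no easiness assumption.

\begin{proposition}
Let $A_n\subset G\subset O_n^+$, with $n$ large, and let $U\subset\mathbb C^n$ be the constituent containing the vectors of sum zero. Then either $G$ preserves a maximal abelian $*$-subalgebra of $M_n$, or its image in $O^+(U)$ is covered by Theorem 8.1.
\end{proposition}

\begin{proof}
A 3-cycle has $r=2$, so only primitivity has to be checked. Let $B\subset End(U)$ be an invariant unital $*$-subalgebra. If $A_n$ permutes its minimal central projections nontrivially, there are $n$ of them, and $B$ is maximal abelian in $M_n$. Otherwise each block gives a tensor decomposition of a representation of $A_n$. Nontrivial projective representations of $A_n$ have dimension at least $n-1$, so these decompositions are trivial.

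Apart from $\mathbb C$ and $End(U)$, this leaves $\mathbb C\oplus\mathbb C1_{n-1}$ and $\mathbb C\oplus M_{n-1}$, with $U=\mathbb C^n$. In both cases the intertwiner $\sum yy^*$, summed over an orthonormal basis of $B$, is not scalar. This contradicts the irreducibility of $U$.
\end{proof}

For $G\subset S_n^+$ the representation $U^2$ contains $U$, so only $S_n^+,S_n,A_n$ can appear. For $O_n\subset G$, and for $G$ containing the bistochastic group $B_n$, the action on $U$ is always primitive. In this sense the rigidity found in \cite{bcs} depends, for large $n$, neither on partitions nor on the symmetric group.

\section{Concluding remarks}

Theorem 8.1 falls short of the best conceivable statement in several respects:

\begin{enumerate}
\item The exponent. The action of $O_k$ on $\Lambda^2\mathbb C^k$ is primitive for large $k$ and is not in our list, and a reflection acts there with $r=k-1\sim\sqrt{2n}$. So the natural conjecture, matching \cite{gsa}, is that $n\geq Cr^2$ suffices. We have not proved this. Outside section 2, our arguments use only $r^2=o(n)$.

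\item Small dimensions. We have not computed $C$. The exceptional Weyl groups show that some lower bound on $n$ is needed even for reflections.

\item Twists. To list the quantum groups $G$ themselves, one would have to determine which fiber functors on the eight categories admit an element of small rank, and then the extensions from $PG$ to $G$.

\item The unitary case. Lemma 6.2 uses the same projection in consecutive positions, and so relies on the self-duality of $V$. For $G\subset U_n^+$ we do not know how to exclude twists of $S_{n^2}$ acting on $M_n$.
\end{enumerate}

\end{document}
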